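# Linear algebraic groups over local fields satisfy the Baum–Connes conjecture and are of type I

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the group of rational points of an arbitrary linear algebraic group over a local field of positive characteristic. We prove that $G$ satisfies the Baum–Connes conjecture and that $G$ is of type I. If the algebraic group is unipotent, every irreducible smooth representation of $G$ is admissible and unitarizable. We deduce the Baum–Connes conjecture for all linear adelic groups over global function fields.

## 1. Introduction

A second countable locally compact group $\Gamma$ *satisfies BC for* a $\Gamma$-$C^*$-algebra $D$ if the assembly map $K_*^{\rm top}(\Gamma;D)\to K_*(D\rtimes_r\Gamma)$ is bijective. It *satisfies BC* if this holds for $D=\mathbb C$.

### Previous results

BC was proved for amenable groups by Higson and Kasparov [HK] and for reductive groups over local fields by Lafforgue [La1]. Chabert, Echterhoff and Nest [CEN] proved it for all linear algebraic groups over local fields of characteristic zero. In characteristic $p$, the group $k^n\rtimes \mathrm{SL}_n(k)$ was treated in [CE2]. Echterhoff, Li and Nest [ELN] treated several more families with Levi decompositions, including the Jacobi groups for $p>2$, and posed the general case as an open problem.

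The representation theory of these groups is a basic obstacle. In characteristic zero they are of type I, by work of Dixmier [Di], Duflo [Du], and Bekka and Echterhoff [BE]. In characteristic $p$ this was known for reductive groups (Bernstein [Be]) and quasi-reductive groups (Solleveld [So]). For unipotent groups there were results on exponentials of Lie algebras of class less than $p$ [Ho, EK], on algebra groups [Bo], and on two-step groups with bilinear commutator [CC]. The general unipotent case is recorded as open in [BE] and [CC]. Boyarchenko [Bo] asked whether irreducible smooth representations of unipotent groups are admissible and unitarizable.

### New results

**Theorem A.** *Let $G$ be the group of rational points of a linear algebraic group over a local field of characteristic $p>0$. Let $\widetilde G$ be a topological central extension of $G$ by a finite group of order prime to $p$, for example $\widetilde G=G$. Then $\widetilde G$ satisfies BC and is of type I.*

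There is no assumption on $p$, on connectedness, on the unipotent radical, or on the existence of a Levi factor.

**Theorem B.** *If the algebraic group is unipotent, then $G$ is CCR, and every irreducible smooth complex representation of $G$ is admissible and unitarizable.*

Together with [CEN] and [BE], Theorem A gives the statement in the title. It also gives the function field counterpart of the adelic theorem of [CEO]; the reductive case is in [BMP].

**Corollary C.** *For every linear algebraic group $\mathbf G$ over a global function field $F$, the group $\mathbf G(\mathbb A_F)$ satisfies BC.*

### Method

As in characteristic zero, we use Mackey's method to reduce to a Heisenberg normal subgroup. There are three new difficulties.

First, there is no exponential map, and the action on characters of a unipotent group involves the Cartier operator. We show that all such characters are residues of polynomials over a lift of the field to characteristic zero (§3). It follows that the relevant stabilizers and orbits become algebraic after Weil restriction along a power of Frobenius (§2).

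Second, Weil restriction increases dimension, so induction on dimension fails. We use an induction on flags in one fixed representation (§6).

Third, the reduction ends with finite covers of open subgroups of quasi-reductive groups, possibly of infinite index. We prove uniform admissibility and rapid decay for these (§4).

### Conventions and quoted results

Every local field of characteristic $p$ is a finite extension of $k=\mathbb F_p((t))$. By Weil restriction we work over $k$ throughout. Locally compact groups are second countable, characters are continuous and unitary, and $\mathcal K$ denotes the compact operators on a separable Hilbert space.

We use Mackey's theory [Ma], the structure theory recalled in §2 and §4, and the following results.

* **(Z)** If a linear algebraic $k$-group $\mathbf H$ acts on a $k$-variety $\mathbf X$, the $\mathbf H(k)$-orbits in $\mathbf X(k)$ are locally closed [BZ, 6.8 and 6.15].
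* **(E)** If $N$ is a closed amenable normal subgroup of $\Gamma$, then $\Gamma$ satisfies BC for $D$ if and only if the twisted action of $(\Gamma,N)$ on $D\rtimes N$ satisfies BC ([CEO, Theorem 2.1] and [HK]). Every twisted action of $(\Gamma,N)$ is Morita equivalent to an action of $\Gamma/N$, and BC is invariant under Morita equivalence [Ec, CE1].
* **(O)** Let an exact group $\Gamma$ act on a separable type I algebra $D$ whose spectrum is Hausdorff and totally disconnected, with locally closed orbits. If each stabilizer $\Gamma_\pi$ satisfies BC for $\mathcal K(H_\pi)$, then $\Gamma$ satisfies BC for $D$ [ELN, Corollary 2.6]. (The hypothesis there on strata holds because a Hausdorff open image of a locally compact totally disconnected space has a base of compact open sets.) Finite extensions of closed subgroups of $\mathrm{GL}_n(k)$ are exact [KW].
* **(L)** Suppose that $\Gamma$ acts properly and isometrically on an affine Bruhat–Tits building. If some unconditional completion of $C_c(\Gamma)$ is a subalgebra of $C_r^*(\Gamma)$ stable under holomorphic functional calculus, then $\Gamma$ satisfies BC [La1, Corollary 0.0.3].
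* **(K)** If every central extension of $\Gamma$ by $\mathbb T$ satisfies BC, then $\Gamma$ satisfies BC for every action on $\mathcal K$ [CEN, Proposition 2.7].

## 2. $\lambda$-algebraic groups

For $q=p^r$, each $x\in k$ has a unique expansion
$$x=\sum_{0\le i<q}t^i\,\lambda_{r,i}(x)^q .$$
The $\lambda_{r,i}$ are continuous and additive. They are the $\lambda$-functions familiar from the model theory of fields. A *$\lambda$-polynomial of level $r$* on $k^d$ is a polynomial over $k$ in the functions $\lambda_{r,i}(x_j)$.

Since $\lambda_{s,j}\circ\lambda_{r,i}=\lambda_{r+s,\,i+qj}$, a $\lambda$-polynomial of level $r$ is also one of every higher level. Since $\lambda_{r,i}(cy^q)=\lambda_{r,i}(c)y$, the function $\lambda_{r,i}\circ P$ is a $\lambda$-polynomial for every ordinary polynomial $P$. Hence $\lambda$-polynomial maps are closed under composition.

A subgroup $H\subset \mathrm{SL}_n(k)$ is *$\lambda$-algebraic* if it is the zero set of finitely many $\lambda$-polynomials in the matrix entries. An example is $\mathrm{SL}_n(\mathbb F_p((t^p)))$.

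Consider the Weil restriction of $\mathrm{SL}_n$ from $k^{1/q}$ to $k$. Raising entries to the $q$-th power identifies its group of $k$-points with $\mathrm{SL}_n(k)$, and its regular functions with the $\lambda$-polynomials of level $r$. If $H$ is defined at level $r$, its Zariski closure in this Weil restriction is a smooth affine $k$-group $\mathbf H$, and $\mathbf H(k)=H$ as topological groups. We call $\mathbf H$ a *model* of $H$.

We take models of finitely many groups at a common level. By Zariski density, inclusions, normality and commutator relations pass to the models. Call $H$ *unipotent* if its elements are unipotent matrices. Equivalently, $H$ has $p$-power exponent, so its models are then unipotent.

We recall some facts from [CGP, Appendix B]. A smooth connected unipotent $k$-group is *split* if it is an iterated extension of copies of $\mathbf G_a$. Such a group is an affine space as a variety, and its torsors over affine varieties are trivial. Quotients of split groups are split, and a commutative split group killed by $p$ is isomorphic to $\mathbf G_a^d$. A smooth unipotent group $\mathbf A$ has a largest split subgroup $\mathbf A_s$. The quotient $\mathbf A^0/\mathbf A_s$ is *wound*: it receives no nonconstant $k$-morphism from the affine line. A wound group has a compact group of $k$-points [Oe, VI.1].

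For a unipotent $\lambda$-algebraic group $A$, let $A^+$ be the union of the images of all $\lambda$-polynomial maps $k^d\to A$ that send $0$ to $1$.

**Lemma 2.1.** *For every model $\mathbf A$ we have $A^+=\mathbf A_s(k)$. Thus $A^+$ is a cocompact $\lambda$-algebraic subgroup of $A$, normalized by the normalizer of $A$.*

*Proof.* As $\mathbf A_s$ is an affine space, $\mathbf A_s(k)\subset A^+$. Conversely, let $c:k^d\to A$ be $\lambda$-polynomial with $c(0)=1$. Expressed in the $\lambda$-coordinates of $k^d$ of a sufficiently high level, $c$ is a morphism from an affine space to $\mathbf A^0$. Modulo $\mathbf A_s$ it is constant on each line through $0$. So its values lie in $\mathbf A_s(k)$. ∎

Call $A$ *split* if $A=A^+$. Then all its models are split. The group $A^+$ is always split.

**Lemma 2.2.** *Let a $\lambda$-algebraic group $H$ act on $k^d$ by a $\lambda$-polynomial map $H\times k^d\to k^d$. Then the stabilizers are $\lambda$-algebraic and the orbits are locally closed.*

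*Proof.* The first assertion is clear. Each coordinate of $h\xi$ is a finite sum $\sum a_\nu(h)b_\nu(\xi)$ with $\lambda$-polynomials $a_\nu,b_\nu$. Hence the functions $\xi\mapsto(h\xi)_j$, for $h\in H$ and $1\le j\le d$, span a finite-dimensional $H$-stable space $M$ of $\lambda$-polynomials.

Evaluations at points span $M^*$. So the matrix coefficients of $H$ on $M^*$ are linear combinations of the $\lambda$-polynomials $h\mapsto f(h\xi)$, with $f\in M$. Thus $M^*$ is an algebraic representation of some model of $H$. The evaluation map $k^d\to M^*$ is continuous, equivariant and injective. Each orbit in $k^d$ is therefore the preimage of an orbit in $M^*$, and (Z) applies. ∎

## 3. Characters of split unipotent groups

The following construction is suggested by the Schmid–Witt residue formula. Put $\mathcal O=\mathbb Z_p[[t]][t^{-1}]$, so that $\mathcal O/p\mathcal O=k$. On $\mathcal O[1/p]$ define
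$$\sigma\Big(\sum c_jt^j\Big)=\sum c_jt^{pj},\qquad \kappa\Big(\sum c_jt^j\Big)=\sum c_{pj}t^{j},\qquad \mathrm{CT}\Big(\sum c_jt^j\Big)=c_0 .$$
Then $\kappa(c\,\sigma(u))=\kappa(c)u$ and $\mathrm{CT}\circ\kappa=\mathrm{CT}$. For $u\in\mathcal O$ we have $\sigma(u)\equiv u^p \bmod p\mathcal O$.

Let $\mathcal D_d$ be the additive group of polynomials $P\in\mathcal O[1/p][x_1,\dots,x_d]$ whose first partial derivatives have coefficients in $\mathcal O$. By the chain rule, these groups are stable under substitution of polynomials with coefficients in $\mathcal O$. Since $p^j/j!\in p\mathbb Z_p$ for $j\geq1$, Taylor's formula gives
$$P(x+py)\equiv P(x) \pmod{p\mathcal O}\qquad(P\in\mathcal D_d,\ x,y\in\mathcal O^d).\tag{3.1}$$

Fix an injective character $\varepsilon$ of $\mathbb Q_p/p\mathbb Z_p$. For $P\in\mathcal D_d$ and $x\in k^d$, put
$$f_P(x)=\varepsilon(\mathrm{CT}\,P(\tilde x)),$$
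where $\tilde x\in\mathcal O^d$ is any lift of $x$. This is well defined by (3.1), and it is locally constant. We call $f_P$ a *phase*. A phase on an affine $k$-variety is the pullback of some $f_P$ by a morphism to affine space.

Phases form a group under multiplication and are stable under pullback. The function $\psi(x)=\varepsilon(\mathrm{CT}\,\tilde x)$ is a nontrivial character of $k$. So the characters of $k^d$ are the phases $x\mapsto\psi(\xi\cdot x)$, for $\xi\in k^d$.

**Lemma 3.1.** *Let $D\ge1$. Let $P\in\mathcal D_d$ have degree at most $D$, and let $P_D$ be its homogeneous part of degree $D$.*

1. *If $f_P$ is constant, then $dP_D\equiv0 \bmod p$.*
2. *If $dP_D\equiv 0\bmod p$, then $f_P=f_{P'}$ for some $P'\in\mathcal D_d$ of degree less than $D$.*
3. *If $P=\sum c_jx^j\in\mathcal D_1$ and $f_P$ is constant, then $\sum_{s\ge0}\kappa^s(c_{p^s})\in p\mathcal O$.*

*Proof.* (1) Suppose that $\partial_iP_D\not\equiv0 \bmod p$. Since $k$ is infinite, there are $u\in\mathcal O^d$ and $w\in\mathcal O$ with $\mathrm{CT}(w\,\partial_iP_D(u))\notin p\mathbb Z_p$. With $e_i$ the $i$-th basis vector,
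$$P(t^{-M}u+t^{M(D-1)}we_i)-P(t^{-M}u)=\sum_{D'\le D}\ \sum_{j\ge1}t^{M(jD-D')}\,\frac{w^j}{j!}\,\partial_i^jP_{D'}(u).$$
We have $jD-D'>0$ unless $(j,D')=(1,D)$. So for large $M$ the constant term of this expression is $\mathrm{CT}(w\,\partial_iP_D(u))$. Hence $f_P$ is not constant.

(2) Let $cx^m$ be a term of $P_D$, in multi-index notation. Then $m_ic\in p\mathcal O$ for all $i$. If some $m_i$ is prime to $p$, then $c\in p\mathcal O$, and we delete the term. Otherwise $m=pm'$, and both $cx^{m'}$ and $\kappa(c)x^{m'}$ lie in $\mathcal D_d$. By (3.1), $c\tilde x^{pm'}\equiv c\,\sigma(\tilde x^{m'}) \bmod p\mathcal O$. So we may replace the term by $\kappa(c)x^{m'}$.

(3) The two operations in (2) preserve the stated sum modulo $p\mathcal O$. By (1), they can be repeated until $P$ is constant. ∎

For a $\mathbb T$-valued function $f$ on a group, write $\delta f(a,b)=f(ab)f(a)^{-1}f(b)^{-1}$. The next lemma is an analogue of Lazard's lemma on symmetric cocycles.

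**Lemma 3.2.** *If $g:k\to\mathbb T$ is continuous and $\delta g$ is a phase on $k^2$, then $g$ is a phase.*

*Proof.* Write $\delta g=f_P$ with $\deg P\le D$, and use induction on $D$. If $D=0$, then $g$ is a constant phase times a character.

Let $D\ge1$, and let $c_1,c_2\in k[x,y]$ be the reductions of the two partial derivatives of $P_D$. The polynomials
$$P(x,y)+P(x+y,z)-P(y,z)-P(x,y+z)\quad\text{and}\quad P(x,y)-P(y,x)$$
have trivial phase. Apply Lemma 3.1(1) to the first, take the $z$-derivative, and set $z=0$. Writing $c_2(x,0)=ax^{D-1}$, we get
$$c_2(x,y)=a\big((x+y)^{D-1}-y^{D-1}\big).$$
The second polynomial gives $c_1(x,y)=c_2(y,x)$.

Put $R=\tilde ax^D/D\in\mathcal D_1$. Then $P_D$ and $R(x+y)-R(x)-R(y)$ have the same differential modulo $p$. By Lemma 3.1(2), $\delta(g/f_R)$ is the phase of a polynomial of degree less than $D$. So $g/f_R$ is a phase by induction. ∎

**Proposition 3.3.** *If $\mathbf A$ is a split unipotent $k$-group, every character $\phi$ of $\mathbf A(k)$ is a phase on $\mathbf A$.*

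*Proof.* Use induction on the dimension. Choose a split normal subgroup $\mathbf A'$ with quotient $\mathbf G_a$, and a section $s:\mathbf G_a\to\mathbf A$ of varieties. By induction, $\phi$ is a phase on $\mathbf A'$. Now $\delta(\phi\circ s)$ is the pullback of this phase by the morphism $(x,y)\mapsto s(x+y)s(y)^{-1}s(x)^{-1}$. So $\phi\circ s$ is a phase by Lemma 3.2. Finally, $(a,x)\mapsto a\,s(x)$ is an isomorphism of varieties $\mathbf A'\times\mathbf G_a\to\mathbf A$, and $\phi(a\,s(x))=\phi(a)\phi(s(x))$. ∎

**Lemma 3.4.** *Let $\mathbf Y$ be a closed subvariety of affine $m$-space, and let $f$ be a phase on $\mathbf Y\times\mathbf G_a^d$. Suppose that $f(y,x)=\psi(b(y)\cdot x)$ for a map $b:\mathbf Y(k)\to k^d$. Then $b$ is the restriction of a $\lambda$-polynomial map.*

*Proof.* Restricting to the coordinate axes, we may assume $d=1$. Write $f$ as the restriction of $f_P$, where $P=\sum_jP_j(y)x^j\in\mathcal D_{m+1}$. Each $P_j$ lies in $\mathcal D_m$. For $y\in\mathbf Y(k)$, let $\tilde b$ lift $b=b(y)$. Lemma 3.1(3), applied to $P(\tilde y,x)-\tilde bx$, gives
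$$\tilde b\equiv\sum_s\kappa^s\big(P_{p^s}(\tilde y)\big)\pmod{p\mathcal O}.$$

We first remove the operators $\kappa^s$. Choose $q=p^r\ge\deg P$, put $z_{ji}=\lambda_{r,i}(y_j)$, and use the lift $\tilde y_j=\sum_it^i\tilde z_{ji}^{\,q}$. Then $P_{p^s}(\tilde y)=P'_s(\tilde z^{\,q})$ for fixed polynomials $P'_s\in\mathcal D_{mq}$, where powers are taken coordinatewise. Since $\tilde z^{\,q}\equiv\sigma^s(\tilde z^{\,q/p^s})\bmod p$, (3.1) gives
$$\kappa^s\big(P_{p^s}(\tilde y)\big)\equiv(\kappa^sP'_s)(\tilde z^{\,q/p^s})\pmod{p\mathcal O}.$$
On the right, $\kappa^s$ is applied to the coefficients, which preserves $\mathcal D_{mq}$. Thus there is a fixed $R\in\mathcal D_{mq}$ with $\tilde b\equiv R(\tilde z) \bmod p\mathcal O$ for every lift $\tilde z$ of $z$.

We now remove the denominators. Choose $e$ such that $p^eR$ has coefficients in $\mathcal O$. Put $w_{\nu i}=\lambda_{e,i}(z_\nu)$, and use the lift $\tilde z_\nu=\sum_it^i\tilde w_{\nu i}^{\,p^e}$. Then
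$$p^e\tilde b\equiv R'(\tilde w^{\,p^e})\pmod{p^{e+1}\mathcal O}$$
for a fixed polynomial $R'$ over $\mathcal O$.

The Frobenius lift $\sigma$ defines the standard ring homomorphism from $\mathcal O$ to the Witt vectors $W_{e+1}(k)$, lifting reduction modulo $p$. It sends $\tilde w^{\,p^e}$ to the Teichmüller representative of $w^{p^e}$, and $p^e\tilde b$ to $(0,\dots,0,b^{p^e})$. Witt addition and multiplication are polynomial. So $b^{p^e}$ is a fixed polynomial over $k$ in $w$. Applying $\lambda_{e,0}$ expresses $b$ as a $\lambda$-polynomial in $y$. ∎

Suppose that $[B,B]\subset Z\subset B$ and that $\chi$ is a $B$-invariant character of $Z$. Then $\chi([b,b'])$ is an alternating bicharacter of $B/Z$. Put
$$\operatorname{rad}B=\{b\in B:\chi([b,b'])=1\text{ for all }b'\in B\}.$$
The following proposition replaces Kirillov theory in our argument.

**Proposition 3.5.** *Let $H$ be $\lambda$-algebraic. Let $Z\subset B$ be split unipotent normal subgroups of $H$ such that $B/Z$ is abelian and killed by $p$. Let $\chi$ be an $H$-invariant character of $Z$.*

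1. *The group $\operatorname{rad}B$ is $\lambda$-algebraic, and the commutator pairing identifies $B/\operatorname{rad}B$ with its Pontryagin dual.*
2. *Suppose that $\operatorname{rad}B=B$. Then $H$ acts on the space $X$ of characters of $B$ extending $\chi$ with locally closed orbits and $\lambda$-algebraic stabilizers.*

*Proof.* Pass to models. There is a quotient map $\mathrm{pr}:\mathbf B\to\mathbf B/\mathbf Z\cong\mathbf G_a^d$ with a section $s$ of varieties. Identify the dual of $B/Z=k^d$ with $k^d$ using $\psi$.

(1) By Proposition 3.3, $\chi([b,s(x)])$ is a phase in $(b,x)$. By Lemma 3.4, the homomorphism $\beta:B\to k^d$ defined by the pairing is $\lambda$-polynomial. Apply Lemma 2.2 to the action $b\xi=\xi+\beta(b)$. It shows that $\ker\beta=\operatorname{rad}B$ is $\lambda$-algebraic, and that the subgroup $\beta(B)$ is locally closed, hence closed. The annihilator of $\beta(B)$ is $(\operatorname{rad}B)/Z$. Duality and the open mapping theorem finish the proof.

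(2) The group $B/\ker\chi$ is abelian, so there exists $\phi_0\in X$. The formula $\phi_\xi(b)=\phi_0(b)\psi(\xi\cdot \mathrm{pr}\,b)$ identifies $X$ with $k^d$. In these coordinates the action satisfies
$$\psi((h\xi)\cdot x)=\phi_0\big(h^{-1}s(x)h\big)\;\psi\big(\xi\cdot\mathrm{pr}(h^{-1}s(x)h)\big)\;\phi_0(s(x))^{-1}.$$
By Proposition 3.3, the right side is a phase in $(h,\xi,x)$. Apply Lemma 3.4 and then Lemma 2.2. ∎

## 4. Covers of open subgroups of quasi-reductive groups

Call a smooth affine $k$-group $\mathbf Q$ *quasi-reductive* if $\mathbf Q^0$ has no nontrivial split unipotent normal subgroup. Put $Q=\mathbf Q(k)$. A *cover over $\mathbf Q$* is a locally compact group $E$ with a continuous open homomorphism $E\to Q$, written $g\mapsto\bar g$, whose kernel is finite and central. It need not be surjective.

**Proposition 4.1.** *Every cover over a quasi-reductive group is CCR and satisfies BC for every action on $\mathcal K$.*

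The proof occupies this section.

### 4.1. Structure

Let $\mathbf S$ be a maximal split torus of $\mathbf Q$, and put $\Lambda=\{\mu(t):\mu\in X_*(\mathbf S)\}$. A cocharacter $\mu$ defines subgroups $\mathbf P(\mu)=\mathbf Z(\mu)\ltimes\mathbf U(\mu)$ of $\mathbf Q^0$, where $\mathbf Z(\mu)$ is its centralizer and $\mu(t)$ contracts $\mathbf U(\mu)(k)$ [CGP, §2.1].

Solleveld proved the Iwasawa and Cartan decompositions for $\mathbf Q^0(k)$ [So, Theorems 4 and 5]. The centralizer of $\mathbf S$ in $\mathbf Q^0(k)$ is compact modulo $\mathbf S(k)$ [So]. We need only these consequences:
$$Q/\mathbf P(\mu)(k)\text{ is compact},\qquad Q=\Omega_0\Lambda\Omega_0\ \text{ for some compact }\Omega_0\subset Q.\tag{4.1}$$

The group $\mathbf Z(\mu)$ is again quasi-reductive. Indeed, the $k$-unipotent radical $\mathbf R$ of $\mathbf Q^0$ is wound, and $\mathbf Z(\mu)$ maps onto a torus centralizer in $\mathbf Q^0/\mathbf R$, which is pseudo-reductive [CGP, 1.2.4]. A split unipotent normal subgroup of $\mathbf Z(\mu)$ therefore lies in $\mathbf R$, and so is trivial.

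Embed $\mathbf Q$ in some $\mathrm{SL}_n$ with $\mathbf S$ diagonal. Let $K_m=\{g\in Q:g\equiv1 \bmod t^m\}$. Let $\ell(g)$ be the logarithm of the largest absolute value of an entry of $g$ or $g^{-1}$. We pull this length function back to groups mapping to $Q$.

Let $E$ be a cover. Fix a compact open subgroup of $E$ that meets the kernel trivially, and use it to lift small subgroups of $Q$ to $E$. Below, $m$ is always sufficiently large. For each compact $\Omega\subset E$ there is $c$ with $\omega K_{m+c}\,\omega^{-1}\subset K_m$ for all $\omega\in\Omega$. Also, $\Omega$ meets at most $C^m$ left or right cosets of $K_m$, for some constant $C$.

For a compact open subgroup $J$, let $e_J$ be the averaging idempotent, let $\mathcal H_J$ be the Hecke algebra, and put $\nu_J(g)=|JgJ/J|$.

**Lemma 4.2.** *There are a compact set $\Omega\subset E$ and finitely many commutative monoids $A\subset E$ such that the sets $\Omega A\Omega$ cover $E$. Each $A$ has generators $a_1,\dots,a_l$ and a sequence of compact open subgroups $J_m$ with the following properties.*

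1. *$\bar a_j=\mu_j(t)$ for cocharacters $\mu_j$, and $\sum n_j\le C\ell(\prod a_j^{n_j})$ for all $n_j\ge0$.*
2. *$K_{m+c}\subset J_m\subset K_{m-c}$ for a constant $c$.*
3. *For $J=J_m$, the maps $a\mapsto e_Jae_J$ and $a\mapsto\nu_J(a)$ are multiplicative on $A$.*

*Proof.* Let $\Gamma$ be the image of $E$, and fix a compact open subgroup $K\subset\Gamma$. By (4.1), $Q$ is a finite union of sets $Kx\Lambda yK$. If $\Gamma\cap x\Lambda y$ is nonempty, it is a coset of $\Gamma\cap x\Lambda x^{-1}$. The preimage of the latter group in $E$ is a finite central extension of a lattice. It therefore has a free abelian subgroup $\Lambda_x$ of finite index. So $E$ is a finite union of sets $\Omega\Lambda_x\Omega$.

Cut $\Lambda\otimes\mathbb R$ into pointed chambers by the coordinate hyperplanes and the kernels of the nonzero weights of $\mathbf S$ on $n\times n$ matrices. For each $x$ and each closed chamber, let $A$ consist of those $a\in\Lambda_x$ for which $x^{-1}\bar ax$ lies in the chamber. By Gordan's lemma, $A$ is generated by finitely many nontrivial elements. A linear form positive on the nonzero points of the chamber gives (1). Let $J_m$ be the lift of $xK_mx^{-1}$. Then (2) holds.

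Let $\mu$ be the $x$-conjugate of a cocharacter in the interior of the chamber. Then $J=J^+J^0J^-$, where the factors are the intersections of $J$ with $\mathbf U(\mu)$, $\mathbf Z(\mu)$ and $\mathbf U(-\mu)$. For $\mathrm{SL}_n$ this is Gaussian elimination. It passes to $\mathbf Q^0$ because the big cell of $\mathbf Q^0$ is its intersection with the big cell of $\mathrm{SL}_n$ [CGP, 2.1.8(3)].

For $a\in A$ we have
$$aJ^+a^{-1}\subset J^+,\qquad aJ^0a^{-1}=J^0,\qquad a^{-1}J^-a\subset J^- .$$
These relations hold in $Q$ by inspection of matrix entries. For large $m$ they lift to $E$ for the finitely many generators, and hence for all of $A$. They give $aJb\subset JabJ$ for $a,b\in A$, and $\nu_J(a)=[J^+:aJ^+a^{-1}]$. This proves (3). ∎

### 4.2. Uniform admissibility

We adapt the arguments of Jacquet and Bernstein. We use the following lemma of linear algebra [Be; BZ, 4.10]: a commutative unital algebra of $d\times d$ matrices with $l$ generators has dimension at most $d^{2\theta}$, where $\theta=1-2^{-l}$.

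**Lemma 4.3.** *For each compact open subgroup $K\subset E$, the dimension of $V^K$ is bounded as $V$ ranges over the irreducible smooth representations of $E$.*

*Proof.* Use induction on $\dim\mathbf Q$. By Clifford theory for normal subgroups of finite index, we may assume that $\mathbf Q$ is connected.

Let $a$ be one of the generators in Lemma 4.2, with $\bar a=\mu(t)$. If $\mu$ is central, a fixed power of $a$ is central in $E$, and so acts on $V$ by a scalar.

Suppose that $\mu$ is not central. Let $P_a$ and $L_a$ be the preimages in $E$ of $\mathbf P(\mu)(k)$ and $\mathbf Z(\mu)(k)$. Put $N_a=\{u\in E:a^jua^{-j}\to1\}$. This is the increasing union of the $a^{-j}$-conjugates of the lift of $J_m\cap \mathbf U(\mu)(k)$. It maps isomorphically onto $\mathbf U(\mu)(k)$, and $P_a=L_a\ltimes N_a$. The space $E/P_a$ is compact, being an orbit of an open subgroup of $Q$ on $Q/\mathbf P(\mu)(k)$. The induction hypothesis applies to $L_a$.

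If the Jacquet module $V_{N_a}$ is nonzero, it is finitely generated over $L_a$, so it has an irreducible quotient $\tau$. Then $V$ embeds in $\operatorname{Ind}_{P_a}^E\tau$, and
$$\dim V^K\le\sum_{g\in P_a\backslash E/K}\dim\tau^{L_a\cap gKg^{-1}} .$$
This is bounded independently of $V$.

We may thus assume that $V_{N_a}=0$ for all generators $a$ with noncentral $\mu$. Each $v\in V$ is then killed by averaging over some compact subgroup of $N_a$. Conjugation by $a^j$ moves that subgroup into $J_m$ once $j\ge m+c(v)$. Hence
$$e_{J_m}a^jv=0\qquad(j\ge m+c(v)).\tag{4.2}$$

Put $d_m=\dim V^{K_m}$. There is a constant $c_1$ such that, with $J=J_{m+c_1}$,
$$e_{K_m}\,\omega a\omega'\,e_{K_m}=e_{K_m}\omega\,(e_Jae_J)\,\omega'e_{K_m}\qquad(\omega,\omega'\in\Omega,\ a\in A).\tag{4.3}$$
Fix $v\neq0$. For large $m$, the space $V^{K_m}$ is spanned by the images of $v$ under the operators (4.3). The set $\Omega v$ is finite, and there are at most $C^m$ operators $e_{K_m}\omega$. By (4.2) and Lemma 4.2(3), only $O(m^l)$ elements $a$ are needed. So $d_m$ is finite and $\log d_m=O(m)$, with a constant depending on $V$.

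By Burnside's theorem, the operators (4.3) span $\operatorname{End}V^{K_m}$. The quoted lemma, applied on the spaces $V^J$, gives
$$d_m^2\le C^{2m}\,d_{m+c_2}^{\,2\theta},$$
where $C$, $c_2$ and $\theta<1$ are independent of $V$. If $d_m\neq0$, iteration yields
$$\log d_m\le\log C\sum_{j<j_0}\theta^j(m+jc_2)+\theta^{j_0}\log d_{m+j_0c_2}.$$
The last term tends to $0$ as $j_0\to\infty$. The remaining bound is independent of $V$. ∎

Thus the simple $\mathcal H_K$-modules have dimension at most some $d$. The Jacobson radical of $\mathcal H_K$ is nil, because $\mathcal H_K$ has countable dimension. It is then zero, because $f^*f$ is not nilpotent when $f\ne0$. By the Amitsur–Levitzki theorem, $\mathcal H_K$ satisfies the standard polynomial identity of degree $2d$. So does its weak closure in any $*$-representation. Therefore $\dim\pi^K\le d$ for every irreducible unitary representation $\pi$, and $E$ is CCR.

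### 4.3. Rapid decay

**Lemma 4.4.** *For $K=K_m$ there are constants $C,s$ such that, in the left regular representation of $Q$,*
$$\|e_Kge_K\|\le C(1+\ell(g))^s\,\nu_K(g)^{-1/2}\qquad(g\in Q).$$
*Moreover, $Q$ is unimodular.*

*Proof.* Apply Lemma 4.2 with $E=Q$. Take $J$ as in (4.3), a generator $a$, and $T=e_Jae_J$. By the polynomial identity, the von Neumann algebra generated by $\mathcal H_J$ on $e_JL^2(Q)$ is a direct integral of matrix algebras of size at most some $d$.

The unit vector $\xi$ proportional to $1_J$ is separating for this algebra, since its right translates span a dense subspace of $e_JL^2(Q)$. Its state is therefore $\int\operatorname{tr}(D_y\,\cdot\,)\,dy$, with $D_y$ positive definite almost everywhere. We have
$$\int\operatorname{tr}\big(D_y\,T_y^{j*}T_y^j\big)\,dy=\|T^j\xi\|^2=\nu_J(a^j)^{-1}=\nu_J(a)^{-j}.$$
The integrand is at least the smallest eigenvalue of $D_y$ times the $2j$-th power of the spectral radius of $T_y$. So that spectral radius is at most $\nu_J(a)^{-1/2}$ almost everywhere.

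Write the contraction $T_y$, in an orthonormal basis, as a diagonal matrix plus a strictly triangular matrix of norm at most $2$. In the expansion of $T_y^j$, words with $d$ or more strictly triangular factors vanish. Hence
$$\|T^j\|\le C(1+j)^d\,\nu_J(a)^{-j/2}.$$
For $g=\omega a'\omega'$ with $a'\in A$, we have $\nu_K(g)\le C\nu_J(a')$ and $\ell(a')\le\ell(g)+C$. The estimate now follows from (4.3) and Lemma 4.2.

Finally, $\nu_K(g^{-1})^{-1/2}\le\|e_Kg^{-1}e_K\|=\|e_Kge_K\|$. So the modular homomorphism $\nu_K(g)/\nu_K(g^{-1})$ is polynomially bounded in $\ell(g)$. Taking powers of $g$ shows that it is trivial. ∎

*End of the proof of Proposition 4.1.* By (K), it suffices to prove BC for every group $\Gamma$ with a continuous open homomorphism to $Q$ that has compact kernel. Such a group is unimodular, and it acts properly on the building of $\mathrm{SL}_n(k)$. Write $\|f\|_{\rm red}$ for the reduced $C^*$-norm, and put $|f|_s=\|(1+\ell)^sf\|_2$.

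Choose $K=K_m$ inside the image of $\Gamma$. By Lemma 4.2, the number of $K$-double cosets in $\{\ell\le R\}$ is polynomially bounded in $R$. Lemma 4.4 and the Cauchy–Schwarz inequality give $s_0>0$ with
$$\|f\|_{\rm red}\le C|f|_{s_0}\tag{4.4}$$
for all $K$-bi-invariant $f\in C_c(Q)$.

Let $K'\subset\Gamma$ be the preimage of $K$, with volume $1$. For $f\in C_c(\Gamma)$ put $f^\natural(g)=(\iint_{K'\times K'}|f(ugu')|^2\,du\,du')^{1/2}$. The block of convolution by $f$ from $L^2(K'y)$ to $L^2(K'x)$ has Hilbert–Schmidt norm $f^\natural(xy^{-1})$. So $\|f\|_{\rm red}\le\|f^\natural\|_{\rm red}$. The function $f^\natural$ descends to a $K$-bi-invariant function on an open subgroup of $Q$, and $|f^\natural|_{s_0}=|f|_{s_0}$. Thus (4.4) holds for all $f\in C_c(\Gamma)$.

The rest is the usual argument for rapid decay (compare [La2]). Fix $s>s_0$. From (4.4) and unimodularity,
$$|f*g|_s\le C\big(|f|_s|g|_{s_0}+|f|_{s_0}|g|_s\big).$$
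So a multiple of $|\cdot|_s$ defines an unconditional completion $\mathcal B\subset C_r^*(\Gamma)$. With $\eta=s_0/s$, Hölder's inequality gives
$$|f^{2j}|_s\le C|f^j|_s^{1+\eta}\|f^j\|_2^{1-\eta}\qquad(f\in\mathcal B).$$
Also $\|f^j\|_2\le\|f\|_{\rm red}^{j-1}\|f\|_2$. Taking $j$-th roots shows that the spectral radius of $f$ in $\mathcal B$ is at most $\|f\|_{\rm red}$. Since $\mathcal B$ is dense, it is stable under holomorphic functional calculus. Now (L) applies. ∎

## 5. Two reduction steps

Fix $\widetilde G\to G\subset\mathrm{SL}_n(k)$ as in Theorem A, with kernel $\Delta$. For $H\subset G$, let $\widetilde H$ be its preimage. If $A\subset G$ is a closed subgroup of unipotent matrices, then $\widetilde A$ is nilpotent of finite exponent. So it is the direct product of $\Delta$ and its closed subgroup of elements of $p$-power order. We identify $A$ with the latter subgroup. This is compatible with inclusions and conjugation.

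A *datum* $(H,Z,\chi)$ consists of a closed subgroup $H\subset G$, a closed normal unipotent subgroup $Z$ of $H$, and an $H$-invariant character $\chi$ of $Z$. A *$\chi$-representation* is a unitary representation of $\widetilde H$ in which $Z$ acts by $\chi$. Let $C^*(H,\chi)$ be the corresponding quotient of $C^*(\widetilde H)$.

Let $\rho$ be a nonzero separable $\bar\chi$-representation, for example an induced one. Then $\widetilde H/Z$ acts by $\operatorname{Ad}\rho$ on the algebra $\mathcal K_\rho$ of compact operators on its space. Up to equivariant Morita equivalence, this action is independent of $\rho$.

Call the datum *good* if $C^*(H,\chi)$ is of type I and $\widetilde H/Z$ satisfies BC for $\mathcal K_\rho$. Theorem A says that $(G,1,1)$ is good.

**Lemma 5.1 (abelian step).** *Let $(H,Z,\chi)$ be a datum, and let $R\supset Z$ be a normal unipotent subgroup of $H$ with $[R,R]\subset\ker\chi$. Assume that $H$ and $R$ are $\lambda$-algebraic. Let $X$ be the space of characters of $R$ extending $\chi$, and suppose that the $H$-orbits in $X$ are locally closed.*

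1. *If $(H_\phi,R,\phi)$ is good for every $\phi\in X$, then $(H,Z,\chi)$ is good.*
2. *If the orbits are closed and every $C^*(H_\phi,\phi)$ is CCR, then $C^*(H,\chi)$ is CCR.*

*Proof.* By Glimm's theorem [Gl], the spectral measure on $X$ of a factor $\chi$-representation is carried by one orbit. By the imprimitivity theorem [Ma], the representation is induced from a $\phi$-representation of some $\widetilde H_\phi$ with isomorphic commutant. This proves the type I assertion. If the orbit is closed, it defines a quotient of $C^*(H,\chi)$ that is Morita equivalent to $C^*(H_\phi,\phi)$ [Gr, Theorem 17]. This proves (2).

For BC, by (E) it suffices to treat the twisted action of $(\widetilde H/Z,R/Z)$ on $D=\mathcal K_\rho\rtimes(R/Z)$. For each $\phi\in X$, the representation $\phi\cdot\rho|_R$ of $R/Z$ implements the action on $\mathcal K_\rho$. So $D\cong C_0(X,\mathcal K_\rho)$, and the action on the spectrum $X$ is the natural one.

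The space $X$ is totally disconnected, since $R/Z$ has finite exponent. The group $\widetilde H/R$ is exact, since $H/R$ is an open subgroup of $(\mathbf H/\mathbf R)(k)$. By (E) and (O), it remains to check BC for the twisted actions of the stabilizers on the fibres.

On the fibre at $\phi$, the action is $\operatorname{Ad}\rho$ and the twist is $r\mapsto\phi(r)\rho(r)$. Let $\rho'$ be a nonzero separable $\bar\phi$-representation of $\widetilde H_\phi$. Consider the compact operators from the space of $\rho'$ to that of $\rho$, with the action $S\mapsto\rho(h)S\rho'(h)^{-1}$. They form a Morita equivalence between this twisted action and the action of $\widetilde H_\phi/R$ on $\mathcal K_{\rho'}$. The latter satisfies BC by hypothesis. ∎

The next proof includes a version of Weil's theorem [We] that the metaplectic cocycle has finite order. We need it for nonlinear automorphisms and for $p=2$.

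**Lemma 5.2 (Heisenberg step).** *Let $(H,R,\phi)$ be a datum, and let $U\supset R$ be a closed normal unipotent subgroup of $H$. Suppose that $W=U/R$ is abelian and that the pairing $\phi([u,u'])$ identifies $W$ with its dual. Suppose also that $H/U$ is an open subgroup of $\mathbf Q(k)$ for a quasi-reductive group $\mathbf Q$. Then the datum is good, and $C^*(H,\phi)$ is CCR.*

*Proof.* By the Stone–von Neumann–Mackey theorem [BK], the quotient of $C^*(U)$ on which $R$ acts by $\phi$ is an algebra of compact operators. Hence so is $\mathcal K_\rho\rtimes W$. BC now follows from (E) and Proposition 4.1, applied to $\widetilde H/U$.

Let $\pi$ be the unique irreducible representation of $U$ in which $R$ acts by $\phi$. Consider the pairs $(h,T)$ with $h\in\widetilde H$ and $T$ a unitary operator such that $T\pi(u)T^{-1}=\pi(huh^{-1})$ for all $u\in U$. They form a central extension $H^\sharp$ of $\widetilde H$ by $\mathbb T$. We reduce it to a finite extension.

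There is a compact open subgroup $L/R\subset W$ equal to its own orthogonal. To find one, start with any compact open subgroup and intersect it with its orthogonal. The result is isotropic and has finite index in its orthogonal. Enlarge it to a maximal isotropic subgroup.

Extend $\phi$ to a character $\tau$ of $L$. In $\operatorname{Ind}_L^U\tau$, let $v$ be the standard unit $\tau$-eigenvector. Its translates by representatives of $U/L$ form an orthonormal basis of $L$-eigenvectors with distinct characters. So this representation is irreducible, and we identify it with $\pi$.

Let $\zeta$ be a primitive $p^n$-th root of unity, and put $\mathcal A=\mathbb Z[\zeta,1/p]$. All characters of subgroups of $U$ take values in $\mathcal A$. Let $M$ be the $\mathcal A$-span of $\pi(U)v$, which is free on the above basis. Call $(h,T)$ *integral* if $TM\subset M$ or $TM\subset\sqrt p\,M$. Integral pairs are closed under multiplication, and they include the pairs $(u,\pi(u))$.

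*Every $h$ has an integral lift.* Take any lift $(h,T)$. The vector $Tv$ spans the eigenspace of $L'=hLh^{-1}$ for a character $\tau'$. Choose a basis vector $w$ not orthogonal to $Tv$. Then $L\cap L'$ acts on $w$ by $\tau'$. Therefore
$$w'=\sum_{x\in L'/(L\cap L')}\tau'(x)^{-1}\pi(x)w$$
is a $\tau'$-eigenvector in $M$. Its squared norm is $[L':L\cap L']$, a power of $p$. After rescaling $T$ we have $Tv=w'/\|w'\|$, and then $(h,T)$ is integral.

*There are finitely many integral scalars.* If $z\in\mathbb T$ is integral, then $z^2\in\mathcal A$ and $z^2\bar z^2=1$. There is only one prime of $\mathbb Q(\zeta)$ above $p$, so $z^2$ has valuation zero there. Thus $z^2$ is an algebraic integer all of whose conjugates have modulus one. By Kronecker's theorem, it is one of the finitely many roots of unity in $\mathbb Q(\zeta)$.

It follows that the integral scalars form a finite group $\Theta$, and that the integral pairs form a subgroup $H'\subset H^\sharp$. The projection onto $\mathbb Cv$ is $\pi(f)$ for a locally constant, compactly supported function $f$ on $U$. So the stabilizer of $\mathbb Cv$ in $H^\sharp$ is open. On this stabilizer, integrality means $Tv\in\Theta v$. Hence $H'$ is closed, and it is a central extension of $\widetilde H$ by $\Theta$.

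Embed $U$ in $H'$ by $u\mapsto(u,\pi(u))$. Then $E=H'/U$ is a cover over $\mathbf Q$, with kernel $\Delta\times\Theta$. The $\phi$-representations of $\widetilde H$ are exactly the representations $h\mapsto T\otimes\pi'(h,T)$, where $\pi'$ is a representation of $E$ in which $z\in\Theta$ acts by $z^{-1}$. Accordingly, $C^*(H,\phi)$ is the tensor product of $\mathcal K$ with a quotient of $C^*(E)$ [Ma, §8; Gr, Theorem 18]. It is CCR by Proposition 4.1. ∎

## 6. Proof of Theorem A

For a flag $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_c=k^n$, put $V_j=0$ for $j<0$, and define
$$N_i=\{g:(g-1)V_j\subset V_{j-c+i}\text{ for all }j\}\quad(0\le i\le c-1),\qquad N=N_{c-1}.$$
These unipotent groups are normalized by the stabilizer of the flag. We have $N_0=1$ and $[N,N_{i+1}]\subset N_i$. Moreover, $g^p\in N_i$ for $g\in N_{i+1}$.

A *state* consists of the following:

* a datum $(H,Z,\chi)$ with $H$ $\lambda$-algebraic and $Z$ split;
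* an $H$-stable flag, of length $c$ say, and an index $i\le c-1$;
* a split normal subgroup $A$ of $H$ with $Z\subset A\subset U$, where $U=(H\cap N)^+$.

We require three conditions:

(a) $(H\cap N_i)^+\subset A$;

(b) $A/Z$ is central in $U/Z$ and is killed by $p$;

(c) $(\operatorname{rad}A)^+=Z$.

Condition (c) makes sense by Proposition 3.5(1). All three conditions hold if $i=0$ and $A=Z$. In particular, $(G,1,1)$ with the trivial flag gives a state.

We prove that the datum of every state is good, by descending induction on $(c,i)$ in lexicographic order. There are only finitely many such pairs, because $c\le n$. The levels of the models play no role in this induction.

**Case 1: $i<c-1$.** Put
$$B_0=\{b\in U:\ b^p\in Z,\ [u,b]\in Z\text{ for all }u\in U\},\qquad B=B_0^+ .$$
The group $B_0$ is Zariski closed at any level at which $U$ and $Z$ are defined, so it is $\lambda$-algebraic. Both $B_0$ and $B$ are normal in $H$ and contain $Z$. We claim that
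$$(H\cap N_{i+1})^+\subset B.\tag{6.1}$$

By (b), $\chi([u,a])$ is a bicharacter of $U\times A$ with values in the $p$-th roots of unity. So commutators and $p$-th powers of elements of $U$ pair trivially with $A$.

Parametrize $U$ and $(H\cap N_{i+1})^+$ by $\lambda$-polynomial maps $u(y)$ and $b(x)$ sending $0$ to $1$. The maps $[u(y),b(x)]$ and $b(x)^p$ are $\lambda$-polynomial, send $0$ to $1$, and take values in $H\cap N_i$. By (a), their values lie in $A$. By the preceding paragraph, they lie in $\operatorname{rad}A$. Hence they lie in $(\operatorname{rad}A)^+=Z$. So $b(x)\in B_0$ for all $x$, and (6.1) follows.

By Proposition 3.5(1), $\operatorname{rad}B$ is $\lambda$-algebraic. Put $R=(\operatorname{rad}B)^+$. This is a split normal subgroup of $H$ containing $Z$, and $[R,R]\subset\ker\chi$. By Proposition 3.5(2), $H$ acts on the characters $\phi$ of $R$ extending $\chi$ with locally closed orbits and $\lambda$-algebraic stabilizers. Each $H_\phi$ contains $B$, because $[B,R]\subset\ker\chi$.

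Now $(H_\phi,R,\phi)$, with the same flag, the index $i+1$ and the subgroup $B$, is a state. Condition (a) follows from (6.1). Condition (b) follows from $B\subset B_0$ and $Z\subset R$. For (c), note that $[B,B]\subset Z$, so $\phi$ and $\chi$ define the same radical of $B$.

All the data $(H_\phi,R,\phi)$ are therefore good by induction. By Lemma 5.1, so is $(H,Z,\chi)$.

**Case 2: $i=c-1$, and the flag is not a composition series of the $H$-module $k^n$.** Refine it to a longer $H$-stable flag. This enlarges $N$, so $Z$ still lies in the new group $U$. The same datum, with the new flag, $i=0$ and $A=Z$, is a state. It is good by induction.

**Case 3: $i=c-1$, and the flag is a composition series.** By (a), $A=U$.

Take models $\mathbf H\supset\mathbf U$, and let $\mathbf U'\supset\mathbf U$ be the largest split unipotent normal subgroup of $\mathbf H^0$. Then $\mathbf U'(k)$ is a normal subgroup of $H$ consisting of unipotent matrices. By Kolchin's theorem, it has nonzero fixed vectors in each simple module $V_j/V_{j-1}$. The fixed space is $H$-stable, so the action on each of these modules is trivial. Thus $\mathbf U'(k)\subset(H\cap N)^+=U$, and $\mathbf U'=\mathbf U$. Consequently $\mathbf Q=\mathbf H/\mathbf U$ is quasi-reductive. As $\mathbf U$ is split, $H/U=\mathbf Q(k)$.

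Put $R=\operatorname{rad}U$. By Proposition 3.5(1), $R$ is $\lambda$-algebraic and $U/R$ is self-dual under the commutator pairing. By (c) and Lemma 2.1, $R/Z$ is compact. So the characters $\phi$ of $R$ extending $\chi$ form a discrete space. Each stabilizer $H_\phi$ is open in $H$ and contains $U$.

Lemma 5.2 shows that every $(H_\phi,R,\phi)$ is good. By Lemma 5.1, so is $(H,Z,\chi)$. This completes the induction and proves Theorem A. ∎

**Remark.** The type I assertion fails for central extensions of order $p$. The additive group $k$ maps onto an infinite discrete $\mathbb F_p$-vector space. Pulling back an infinite extraspecial $p$-group gives a central extension of $k$ by $\mathbb Z/p$ with a discrete quotient that is not virtually abelian. By Thoma's theorem, this extension is not of type I.

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Take $\widetilde G=G$, and start the induction of §6 with a complete $G$-stable flag. Then $G\subset N$. So in every state that arises, $U=H^+$ is cocompact in $H$.

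In Case 1 we have $[U,R]\subset Z$. Hence $U$ acts on the extensions of $\chi$ to $R$ by translations, through a homomorphism $U\to\widehat{R/Z}$. Its orbits are locally closed by Proposition 3.5(2), applied to $U$. Being cosets of a subgroup, they are closed. Since $H/U$ is compact, the $H$-orbits are closed too. Case 2 does not occur. In Case 3 the space of extensions is discrete. By Lemmas 5.1(2) and 5.2, the same induction shows that $G$ is CCR. Equivalently, its irreducible unitary representations are admissible.

Now let $V$ be an irreducible smooth representation, and choose a compact open subgroup $K$ with $V^K\neq0$. As a closed group of unitriangular matrices, $G$ is an increasing union of compact open subgroups. So $\mathcal H_K$ is an increasing union of finite-dimensional $C^*$-algebras, and its completion $e_KC^*(G)e_K$ is an AF algebra. Closure and intersection give mutually inverse bijections between ideals of $\mathcal H_K$ and closed ideals of this AF algebra.

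The annihilator $I$ of the simple module $V^K$ is a prime ideal. Hence $\bar I$ is prime, and it is primitive by separability. Thus $\bar I$ is the kernel of the action on $\pi^K$ for some irreducible unitary representation $\pi$ of $G$. Since $\pi^K$ is finite-dimensional, $\mathcal H_K/I$ is a matrix algebra, and $V^K\cong\pi^K$.

The space $\pi^\infty$ of smooth vectors is irreducible because $\pi$ is admissible. An irreducible smooth representation is determined by any nonzero Hecke module of fixed vectors. So $V\cong\pi^\infty$, which is admissible and unitarizable. ∎

*Proof of Corollary C.* The group $\mathbf G(\mathbb A_F)$ is the union of an increasing sequence of open subgroups $G_S\times K^S$. Here $S$ is a finite set of places, $G_S=\prod_{v\in S}\mathbf G(F_v)$, and $K^S$ is compact.

Each $F_v$ is a finite extension of $k$. So $G_S$ is the group of $k$-points of a product of Weil restrictions, and it satisfies BC by Theorem A. It then satisfies BC for the trivial action on $C^*(K^S)$, which is a direct sum of matrix algebras. By (E), $G_S\times K^S$ satisfies BC. Finally, BC passes to increasing unions of open subgroups [BMP]. ∎
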